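\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
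\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\breve K}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}

\begin{document}
\title[Tate--Shafarevich groups over $\Zp^d$-extensions]{Tate--Shafarevich groups of abelian varieties with arbitrary reduction over $\Zp^d$-extensions}
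\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $F$, let $p$ be an odd prime and let $F_n$ be the layers of a $\Zp^d$-extension of $F$. Write $p^{e_n}$ for the order of the $p$-primary Tate--Shafarevich group of $A$ over $F_n$ modulo its divisible part, and $r_n$ for the corank of the Selmer group. When $A$ is semistable at $p$, we prove that $e_n=P(p^n)+nR(p^n)+O(r_n)$ for polynomials $P$ and $R$ that depend periodically on $n$. Nothing is assumed about the Newton polygons of $A$, the ramification of $p$ or the size of $r_n$. For arbitrary reduction, we show that $e_n=O(p^{dn})$, and that $e_n$ satisfies an analogue of the Cuoco--Monsky formula as soon as $r_n=o(p^{dn})$.
\end{abstract}

\subjclass[2020]{11R23 (primary); 11G10, 11S25 (secondary)}
\keywords{Iwasawa theory, abelian varieties, Tate--Shafarevich groups, non-ordinary primes, multiple $\Zp$-extensions}
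\maketitle

\section{Introduction}
Let $p$ be an odd prime, $F$ a number field and $A/F$ an abelian variety. We fix a $\Zp^d$-extension $F_\infty/F$, where $d\ge1$, with Galois group $\Gamma$. Its finite subextensions are called layers, and $F_n$ is the layer fixed by $\Gamma^{p^n}$. For a layer $L$, let $\sha_p(A/L)$ be the $p$-primary Tate--Shafarevich group modulo its maximal divisible subgroup. This quotient is finite, and the divisible subgroup is conjecturally zero. With $e(M)=\log_p|M|$, we put
\[
e_n=e\big(\sha_p(A/F_n)\big),\qquad r_n=\corank_{\Zp}\Sel_{p^\infty}(A/F_n).
\]

For $d=1$ and ordinary reduction, the growth of $e_n$ was found by Mazur \cite{Maz}. Supersingular elliptic curves over the cyclotomic tower of $\QQ$ were treated by Kurihara, Kobayashi, Perrin-Riou and Sprung \cite{Kur,Kob,PR03,Spr}. Lei and Lim \cite{LL} allowed both reduction types at once. In their work $F_\infty$ is cyclotomic, $p$ is unramified in $F$, and $A$ is an elliptic curve with good reduction above $p$, defined over a subfield in which $p$ splits completely. Assuming that all multiply signed Selmer groups are cotorsion and that the Tate--Shafarevich groups are finite, they showed that $r_n$ is bounded and that $e_n-e_{n-1}$ is an affine function of $p^n$ for large $n$ of either parity.

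Our first result applies to every $A$ and every $F_\infty$.

\begin{lthm}\label{thm:A}\leavevmode
\begin{itemize}
\item[(a)] As $L$ runs through the layers, $e(\sha_p(A/L))=O([L:F])$.
\item[(b)] Suppose that $r_n=o(p^{dn})$. There exist $N\ge1$ and $\mu_i,\lambda_i\in\QQ$, for $i\in\ZZ/N$, such that
\[
e_n=\mu_i\,p^{dn}+\lambda_i\,np^{(d-1)n}+O(p^{(d-1)n})\qquad\text{for }n\equiv i\bmod N.
\]
\end{itemize}
\end{lthm}

Part (b) is the analogue of the class number formula of Cuoco and Monsky \cite{CM}. Its hypothesis takes the place of the cotorsionness of signed Selmer groups, which have not been defined in this generality. It allows unbounded ranks. This matters already for the $\Zp^2$-extension of an imaginary quadratic field, where Heegner points can force $r_n\gg p^n$.

Our second result gives all the terms of $e_n$ that are larger than $r_n$, with no hypothesis on Selmer groups.

\begin{lthm}\label{thm:B}
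Suppose that $A$ is semistable at the primes that ramify in $F_\infty/F$. There exist $N\ge1$ and polynomials $P_i,R_i\in\QQ[x]$, for $i\in\ZZ/N$, of degrees at most $d$ and $d-1$ respectively, such that
\[
e_n=P_i(p^n)+nR_i(p^n)+O(r_n)\qquad\text{for }n\equiv i\bmod N,\ n\gg0.
\]
\end{lthm}

The formula of \cite{LL} has been extended in several directions. I\c{s}\i k and Lei \cite{IL}, building on \cite{IP}, treat supersingular abelian varieties of $\mathrm{GL}_2$-type when $p$ splits completely in $F$. Forr\'as and Lei \cite{FL} treat certain CM curves with additive reduction. Kundu and M\"uller \cite{KM} treat split prime $\Zp$-extensions of imaginary quadratic fields, including some cases of unbounded rank. These works all have $d=1$ and rely on signed Coleman maps. For $d\ge2$, the closest non-ordinary results that we know of \cite{LS,DR} concern ranks.

\begin{remark}
If $r_n$ is bounded, Proposition~\ref{prop:reg} shows that the error term in Theorem~\ref{thm:B} can be omitted. For $d=1$, this gives a formula of the same shape as \cite[Theorem~B]{LL}. Unlike that theorem, ours does not identify the coefficients with Iwasawa invariants of a module and does not bound $N$. The supersingular examples above show that $N=1$ is impossible in general. We do not prove that $r_n$ is bounded in the cyclotomic tower, and we do not determine the term $O(r_n)$ when $r_n$ is unbounded. In particular, if $r_n\gg p^{dn}$ we obtain only the bound of Theorem~\ref{thm:A}(a).
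\end{remark}

As in \cite{Kur,Kob,PR03}, we compute $e_n$ one character at a time by means of the dual exponential map. The difficulty is that this map is not interpolated over the Iwasawa algebra at a non-ordinary prime. In \S\ref{S:coh}, we construct a period ring which does not change the Galois cohomology of very ramified twists. In \S\ref{S:cells}, we cover the characters of $\Gamma$ by cells and sum functions over them. This refines Monsky's work \cite{Mon} on power series. In \S\ref{S:local}, we show that determinants of dual exponentials can be approximated on cells by analytic functions, and that they are either zero or bounded below. The matrices used there play the role of Perrin-Riou's map \cite{PR94}, and the operator behind the lower bound imitates a construction of Berger \cite{Ber08}. In \S\ref{S:proofs}, we control the regulator that arises when $r_n>0$ and deduce Theorems~\ref{thm:A} and~\ref{thm:B}.

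\subsection{Notation}
We write $C=\mathbb C_p$, with valuation $\ord$ normalized by $\ord p=1$. Vectors and matrices carry the maximum norm. The tilt $C^\flat$, the map $x\mapsto x^\sharp$, and the ring $\Ainf=W(\cO_{C^\flat})$ with its maps $\theta$ and $\varphi$ have their usual meanings. We fix compatible roots of unity $\zeta_n$ of order $p^n$, and put $\epsilon=(\zeta_n)\in C^\flat$, $\pi=\epsilon-1$ and $t=\log[\epsilon]$.

Let $\Lambda=\Zp[[\Gamma]]$. Let $\hG$ be the group of finite order characters $\Gamma\to C^\times$, and $\hG_n$ its $p^n$-torsion. Cohomology is continuous. We use freely that Iwasawa cohomology is computed by perfect complexes and commutes with derived base change \cite[\S1.6]{FK}. For lattices $M_1,M_2$ in a $\Qp$-vector space, $[M_1:M_2]$ denotes $e(M_1/M)-e(M_2/M)$, where $M=M_1\cap M_2$. A sequence is \emph{of Iwasawa type} if it equals $P_i(p^n)+nR_i(p^n)$ for $n\gg0$, with $P_i,R_i$ as in Theorem~\ref{thm:B}.

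\section{Galois cohomology in ramified towers}\label{S:coh}
Throughout this section, $K\subset C$ is a finite extension of $\Qp$ with inertia group $I\subset G_K$, and $\rho:I\to\Zp$ is a non-zero continuous homomorphism. The twist of a $\Zp[[X]]$-module $M$ by $(1+X)^\rho$ is denoted by $M(\rho)$.

\subsection{Preliminary estimates}
Let $\bK$ be the completed maximal unramified extension of $K$. Let $\bK_m$ be the layers of the $\Zp$-extension of $\bK$ cut out by $\rho$, and $\bK_\infty$ the completion of their union. We write $\sigma_m$ for a generator of its Galois group over $\bK_m$, and $\tr_m:\bK_\infty\to\bK_m$ for the normalized trace.

\begin{lemma}\label{lem:tate}
Suppose that $\zeta_j\in K$, where $j\ge1$. As $m\to\infty$, the projectors of
\[
\bK_\infty=\ker(\tr_{m+j})\oplus\bigoplus_{\zeta^{p^j}=1}\bK_{m+j}^{\sigma_m=\zeta}
\]
have norm $1+o(1)$, and $\sigma_m-1$ has an inverse on $\ker(\tr_{m+j})$ of norm at most $(1+o(1))|\zeta_{j+1}-1|^{-1}$.
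\end{lemma}
\begin{proof}
By \cite[\S3.1]{Tat}, $\|\tr_m\|\le|p|^{-O(p^{-m})}$ and the different of $\bK_{m+1}/\bK_m$ has valuation $1+O(p^{-m})$. The projector onto the $\zeta$-eigenspace is $x\mapsto x_\zeta\tr_m(x/x_\zeta)$ for any eigenvector $x_\zeta$. This gives the first assertion.

The lower ramification number $i_m$ of $\sigma_m$ is the same in all $\bK_l$ with $l>m$. The estimate for the different gives $i_m=e_Kp^{m+1}/(p-1)+O(1)$, where $e_K$ is the ramification index of $K$. Let $l>m+j$, let $v_l$ be the normalized valuation of $\bK_l$, and let $0\ne x\in\bK_l$ satisfy $\tr_{l-1}x=0$. Write $x=x_0+x_1$ with $x_0\in\bK_{l-1}$ and $p\nmid v_l(x_1)$. As $x_0=-\tr_{l-1}x_1$, both $v_l(x_0)$ and $v_l(x)$ are at least $v_l(x_1)-O(1)$. Now
\[
v_l((\sigma_m-1)x_1)=v_l(x_1)+i_m,\qquad v_l((\sigma_m-1)x_0)\ge v_l(x_0)+pi_m.
\]
For large $m$ the first term dominates, so that
\[
\ord((\sigma_m-1)x)-\ord x\le\frac{i_m+O(1)}{e_Kp^l}\le\ord(\zeta_{j+1}-1)+o(1).
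\]
Since the projectors $\tr_l-\tr_{l-1}$ have norm $1+o(1)$, the second assertion follows.
\end{proof}

\begin{lemma}\label{lem:nak}
Let $M$ be an $X$-torsion-free, $X$-adically complete module with a continuous linear action of $I$.
\begin{itemize}
\item[(a)] If $X^c$ kills $H^*(I,M)$, then $X^{2c}$ kills $H^*(I,M/X^m)$ for all $m$.
\item[(b)] If $X^c$ kills $H^i(I,M/X^m)$ for some $m>c$, then $X^c$ kills $H^i(I,M)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from the long exact sequence. In (b), every cocycle $z$ satisfies $X^cz=dy+X^mz'$ for a cochain $y$ and a cocycle $z'$. We iterate and sum the resulting series.
\end{proof}

\subsection{A vanishing result in characteristic $p$}
Consider the punctured disc $0<|X|<1$ over $C^\flat$. The group $I$ acts on functions through their coefficients. Put $Z=\{\epsilon^a-1:a\in\Qp^\times\}$. We write $\cO^+$ for the functions bounded by $1$.

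\begin{lemma}\label{lem:acyclic}
Let $W$ be an $I$-stable connected affinoid in the punctured disc with $W\cap Z=\emptyset$. Then $H^*(I,\cO(W)(\rho))=0$.
\end{lemma}
\begin{proof}
Write $W$ as a disc $|X-x_0|\le|\alpha_0|$ minus finitely many disjoint discs $|X-x_l|<|\alpha_l|$. Three reductions are available.
\begin{itemize}
\item[(i)] We may pass to an open normal subgroup of $I$, by Hochschild--Serre.
\item[(ii)] If $\rho=p\rho'$, we may replace $\rho$ by $\rho'$. Indeed, $(f_i)\mapsto\sum_{i<p}X^if_i^p$ is an isomorphism of topological $I$-modules $\cO(W)(\rho')^{\oplus p}\to\cO(W)(\rho)$.
\item[(iii)] We may replace all $x_l,\alpha_l$ by their $p$-th roots, by applying $\varphi^{-1}$ to coefficients.
\end{itemize}
By (iii), we can make $\delta=\max_l\ord\alpha_l$ as small as we please, while $\delta/c\le\ord X\le\delta$ on $W$ for a fixed integer $c$. We arrange that $(8c+1)\delta\le1/2$. Choose elements of $\overline\QQ_p$ congruent to $x_l^\sharp$ and $\alpha_l^\sharp$ modulo $p$, and let $W'$ be the affinoid over $C$ that they define. Since $W\cap Z=\emptyset$, no $\zeta-1$ with $\zeta\in\mu_{p^\infty}$ lies in $W'$. Hence $\ord(1+X-\zeta)\le\delta$ on $W'$.

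Choose $j$ with $\ord(\zeta_{j+1}-1)<\delta/c$. By (i), we may assume that $K$ contains $\zeta_j$ and the chosen elements. By (i) and (ii), we may then replace $I$ by the absolute Galois group of $\bK_m$, with $m$ large, and assume that $\rho(\sigma_m)=1$. The functions
\[
\big((X-x_0)/\alpha_0\big)^i\quad(i\ge0),\qquad \big(\alpha_l/(X-x_l)\big)^i\quad(i,l\ge1)
\]
form an orthonormal basis of $\cO(W)$, and their analogues form one of $\cO(W')$ \cite[\S2.2]{FvdP}.

Decompose the functions on $W'$ defined over $\bK_\infty$ by Lemma~\ref{lem:tate}. The operator $(1+X)\sigma_m-1$ is multiplication by $(1+X)\zeta-1$ on the $\zeta$-eigenspace. On the remaining summand it is $(\sigma_m-1)+X\sigma_m$, where the first term dominates. So it has an inverse of norm at most $|p|^{-2\delta}$. The higher cohomology of $\cO_C$ over $\bK_\infty$ is almost zero \cite[\S3.2]{Tat}. It follows that $X^{4c}$ kills $H^*(I,\cO^+(W')(\rho))$.

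Modulo elements of valuation $1/2$, we have $\cO_C=\cO_{C^\flat}$, the two bases are fixed by $I$, and multiplication by $X$ has the same matrix in both. Thus $\cO^+(W)/X^{8c+1}$ and $\cO^+(W')/X^{8c+1}$ are isomorphic as $\FF_p[X][I]$-modules. By Lemma~\ref{lem:nak}, $X^{8c}$ kills $H^*(I,\cO^+(W)(\rho))$.
\end{proof}

\subsection{A period ring}
Suppose that $\zeta_b\in K$, where $b\ge1$. Let $a$ run through integers representing $(\ZZ/p^b)^\times$, one of which is $1$, and put
\[
\cB^+=\prod_a\Ainf\langle y\rangle,\qquad 1+X=\Big([\epsilon]^a\big(1+([\epsilon]^{p^b}-1)y\big)\Big)_a\in\cB^+ .
\]
Here $\langle y\rangle$ denotes the $(p,[\epsilon]-1)$-adic completion of the polynomial ring. The action of $G_K$ on $\Ainf$ extends uniquely to each factor so as to fix $X$. The element $X$ is a unit times $[\epsilon]-1$, and $(p,X)$ is a regular sequence. Hence $\cB^+$ and $\cB^+/\Zp[[X]]$ are flat over $\Zp[[X]]$ modulo every power of $(p,X)$.

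\begin{proposition}\label{prop:period}
There exists $c=c(K,\rho,b)$ with the following property. Let $M$ be an $X$-torsion-free, $X$-adically complete $\Zp[[X]]$-module with a continuous linear action of $G_K$. Suppose that $pM\subset X^cM$ and that $I$ acts on $M/X^c$ by $(1+X)^\rho$. Then $X^c$ kills the kernel and the cokernel of
\[
H^i(K,M)\longrightarrow H^i(K,\cB^+\hot_{\Zp[[X]]}M)\qquad(i\ge0).
\]
\end{proposition}
\begin{proof}
We have $\cB^+/p=\cO^+(U)$, where $U$ is the union of the discs $|1+X-\epsilon^a|\le|\pi|^{p^b}$ for $a\in\Zp^\times$. Let $W$ be the annulus $|\pi|^2\le|X|\le|\pi|^{2/p}$, and $W_1$ its inner circle. Let $W_2$ be the complement in $W$ of the open discs $|1+X-\epsilon^a|<|\pi|^{p^b}$ for $a\in\Zp^\times$. There are exact sequences of Banach spaces
\begin{gather*}
0\to\FF_p((X))\to\cO(W)\xrightarrow{\varphi-1}\cO(W_1)\to0,\\
0\to\cO(W)\to\cO(U)\oplus\cO(W_2)\to\cO(U\cap W_2)\to0 .
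\end{gather*}
In the first, $\varphi$ acts on coefficients, and surjectivity follows by taking a smallest solution of each Artin--Schreier equation. Lemma~\ref{lem:acyclic} applies to $W_1$, to $W_2$ and to the components of $U\cap W_2$. So $\FF_p((X))(\rho)\to\cO(U)(\rho)$ induces an isomorphism on $I$-cohomology.

Put $\mathcal Q=(\cO^+(U)/\FF_p[[X]])(\rho)$. By the open mapping theorem and the fact that $\mathrm{cd}_pI=1$, the cohomology $H^*(I,\mathcal Q)$ is killed by some $X^{c_0}$ with $c_0\ge1$. Take $c=4c_0$. The quotient $M'=(\cB^+\hot M)/M$ is $X$-torsion-free and complete. As $M/X^c$ is free over $\FF_p[X]/X^c$, the $I$-module $M'/X^c$ is a direct sum of copies of $\mathcal Q/X^c$. By Lemma~\ref{lem:nak}, $X^{2c_0}$ kills $H^*(I,M')$. Hence $X^c$ kills $H^*(K,M')$.
\end{proof}

\section{Constructible functions}\label{S:cells}
\subsection{Cells}
\begin{defn}
A \emph{flag} of length $k$, where $0\le k\le d$, consists of a basis $\gamma_1,\dots,\gamma_d$ of $\Gamma$, elements $\bar n_1,\dots,\bar n_k\in\widehat\ZZ$ and elements $\xi_{k+1},\dots,\xi_d\in\mu_{p^\infty}$. Its $N$-th \emph{cell}, for $N\ge1$, is the set of $\chi\in\hG$ with $\chi(\gamma_j)=\xi_j$ for $j>k$ and
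\[
\chi(\gamma_i)=\zeta_{n_i}^{a_i},\quad a_i\equiv1\bmod p^N,\quad n_i\equiv\bar n_i\bmod N!,\quad n_i\ge n_{i+1}+N\qquad(i\le k),
\]
where $n_{k+1}=0$. A function $\nu:\hG\to\QQ$ is \emph{constructible} if every flag has a cell on which
\begin{equation}\label{eq:affine}
\nu(\chi)=\mu+\sum_{i\le k}\lambda_ip^{-n_i}
\end{equation}
for some $\mu,\lambda_i\in\QQ$. It is \emph{cellwise constant} if the $\lambda_i$ can always be taken to be zero.
\end{defn}

\begin{lemma}\label{lem:compact}
If one cell is chosen for each flag, then finitely many of the chosen cells cover $\hG$.
\end{lemma}
\begin{proof}
It suffices to show that every ultrafilter on $\hG$ contains all the cells of some flag. For a principal ultrafilter, take $k=0$. Otherwise, write $\chi=\zeta_n^a$ with $a:\Gamma\to\Zp$ surjective. Along the ultrafilter, $n\to\infty$ and $(a,n)$ has a limit $(a_\infty,\bar n_1)$ with $\bar n_1\in\widehat\ZZ$. Choose $\gamma_1$ with $a_\infty(\gamma_1)=1$ and put $\Gamma'=\ker a_\infty$. The ratio of the orders of $\chi$ and $\chi|_{\Gamma'}$ tends to infinity. We conclude by induction on $d$, applied to the image of the ultrafilter on the characters of $\Gamma'$.
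\end{proof}

\begin{proposition}\label{prop:sum}
A constructible function $\nu$ is bounded, and $\sum_{\chi\in\hG_n}\nu(\chi)$ is of Iwasawa type. If $\nu$ is cellwise constant, the polynomials $R_i$ vanish.
\end{proposition}
\begin{proof}
Boundedness follows from Lemma~\ref{lem:compact}. For the rest we use induction on $d$, the case $d=0$ being trivial. Let $a:\Gamma\to\Zp$ be surjective and $\bar n\in\widehat\ZZ$. Choose $\gamma_1$ with $a(\gamma_1)=1$ and put $\Gamma'=\ker a$. Prefixing $(\gamma_1,\bar n)$ turns each flag of $\Gamma'$ into a flag of $\Gamma$. By Lemma~\ref{lem:compact} for $\Gamma'$, there is $N$ such that
\[
\nu(\chi)=\nu_0(\chi|_{\Gamma'})+\nu_1(\chi|_{\Gamma'})p^{-n}
\]
whenever $\chi=\zeta_n^{a'}$ with $n\ge N$, $a'\equiv a\bmod p^N$ and $n\equiv\bar n\bmod N!$. Letting $n\to\infty$ shows that $\nu_0$ and $\nu_1$ are well defined, that $\nu_0$ is constructible and that $\nu_1$ is cellwise constant.

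The congruences define balls in the compact space of pairs $(a,\bar n)$. Two such balls are nested or disjoint, so finitely many of them form a partition. For large $n$, the sum of $\nu$ over the characters of order $p^n$ is therefore a finite sum, depending periodically on $n$, of expressions
\[
p^{n-N}\sum_{\chi'\in\hG'_{n-N}}\nu_0(\chi')+p^{-N}\sum_{\chi'\in\hG'_{n-N}}\nu_1(\chi').
\]
By induction, it is a combination, with periodic coefficients, of $p^{jn}$ for $0\le j\le d$ and $np^{jn}$ for $1\le j<d$. If $\nu$ is cellwise constant, only the $p^{jn}$ with $j\ge1$ occur. We now sum over $n$.
\end{proof}

\subsection{Admissible germs}\label{S:germs}
Fix a flag. A \emph{germ} is a function defined on one of its cells, two functions being identified if they agree on a cell.

Let $K\subset C$ be a finite Galois extension of $\Qp$ containing the $\xi_j$. The field of norms of $K(\mu_{p^\infty})$ is a subfield $\FF((\bar y))$ of $C^\flat$. It is Galois over $\FF_p((\pi))$ with group $\Gal(K(\mu_{p^\infty})/\Qp(\mu_{p^\infty}))$ \cite{Win}. Write $\pi=\bar Q(\bar y)$, and let $s$ be the order of vanishing of $\bar Q'\ne0$. Lift $\bar Q$ to $Q\in W(\FF)[[Y]]$, a unit times a power of $Y$. These data are unchanged if we adjoin $\zeta_b$ to $K$. On doing so with $b$ large, we obtain
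\begin{equation}\label{eq:large}
p^b>3s+2,\qquad\cyc(G_K)=1+p^b\Zp,\qquad G_K\text{ acts trivially on }\FF[[\bar y]]/(\pi^{s+1}).
\end{equation}
We call such a field $K$ \emph{large}. By Hensel's lemma, if $\ord Y_0>0$ is small, then
\begin{equation}\label{eq:hensel}
Q:\{|Y-Y_0|<|Y_0|^s\}\longrightarrow\{|X-Q(Y_0)|<|Y_0|^{2s}\}
\end{equation}
is an isomorphism which multiplies distances by $|Y_0|^s$.

Let $Q_i$ be obtained by applying $\varphi^{-\bar n_i}$ to the coefficients of $Q$, and put $y_n=(\bar y^{1/p^n})^\sharp$. On a small enough cell, $Q_i(y_{n_i})\equiv\zeta_{n_i}-1\bmod p$. So the disc \eqref{eq:hensel} about $y_{n_i}$ contains a unique $Y_i(\chi)$ with $Q_i(Y_i(\chi))=\chi(\gamma_i)-1$. In this way we regard the characters in a small enough cell as points of the rigid space
\[
\Omega_N=\{(Y_1,\dots,Y_k):0<N\ord Y_i<\ord Y_{i+1}\text{ for }i\le k\}
\]
over $K$, where $\ord Y_{k+1}$ stands for $1$. Let $\cK_K$ be the union over $N$ of the rings of bounded analytic functions on $\Omega_N$. Put $X_i=Q_i(Y_i)$. Then $\cK_K$ is a $\Lambda$-algebra via $\gamma_i\mapsto1+X_i$ for $i\le k$ and $\gamma_j\mapsto\xi_j$ for $j>k$.

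\begin{lemma}\label{lem:field}
Every non-zero $f\in\cK_K$ has the form $cY_1^{m_1}\cdots Y_k^{m_k}(1+f_1)$ with $|f_1|<1$ on some $\Omega_N$. In particular, $\cK_K$ is a field of germs, and $\ord f$ has the form \eqref{eq:affine} on a cell.
\end{lemma}
\begin{proof}
We may assume that $|f|\le1$ on $\Omega_N$. The valuations of the terms of its Laurent series are then non-negative affine functions on the simplex defining $\Omega_N$. They lie in a finitely generated monoid, by Gordan's lemma. So there are finitely many terms such that every other term is strictly smaller than one of them throughout $\Omega_N$. After increasing $N$, one of these finitely many dominates the rest. Finally, $Y_i^{-1}$ is bounded by $|p|^{-1}$, and $\ord Y_i(\chi)$ is a fixed multiple of $p^{-n_i}$.
\end{proof}

If $K\subset K'$ are large, then $\cK_K\subset\cK_{K'}$. To see this, write $\bar y$ as a power series in the uniformizer attached to $K'$, lift the series and correct it by \eqref{eq:hensel}. Let $\cK$ be the union of the fields $\cK_K$.

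\begin{defn}
A germ $\phi$ with values in $C^h$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] For every $m$, there is $f\in\cK^h$ with $\ord(\phi-f)\ge m$ on a cell.
\item[(A2)] There are a constant $c$ and a cell at each point of which either $\phi(\chi)=0$ or $\ord\phi(\chi)\le c$.
\end{itemize}
\end{defn}
Admissibility is preserved by direct sums, by constant invertible matrices, and by division by an admissible scalar germ that vanishes nowhere.

\begin{lemma}\label{lem:adm}
If $\phi$ is admissible, there is a cell on which either $\phi$ is identically zero or $\ord\phi$ has the form \eqref{eq:affine}.
\end{lemma}
\begin{proof}
Apply (A1) with $m\ge c+2$. By Lemma~\ref{lem:field}, either $f=0$ or $\ord f$ has the form \eqref{eq:affine} on a cell. In the latter case, we may assume that $|\ord f-\mu|<1/2$ there. If $f\ne0$ and $\mu\le c+1$, then $\ord\phi=\ord f$. Otherwise $\ord\phi>c$, and so $\phi=0$.
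\end{proof}

\section{Local analysis via dual exponential maps}\label{S:local}
Fix an unramified character $\eta:G_{\Qp}\to1+p\Zp$ of infinite order. Let $K\subset C$ be finite over $\Qp$ and let $\kappa:G_K\to\Gamma$ be a continuous homomorphism. Let $T$ be $\Zp$, $\Zp(\eta)$, $\Zp(1)$ or the Tate module of an abelian variety over $K$. Put $V=T[1/p]$ and $\omega_T=(V\otimes C)^{G_K}$. We trivialize $\omega_{\Zp(\eta)}$ by a unit period.

For $\chi\in\hG$, let $E$ be a finite extension of $K$ containing its values. By \cite{Tat},
\[
\cL_\chi=H^1(K,C\otimes_KE(\chi\kappa))
\]
is a line over $E$, and its formation is compatible with enlarging $K$ and $E$. A class $z\in H^1(K,T\otimes\Lambda(\kappa))$ has an image
\[
[z]_\chi\in H^1(K,V\otimes C\otimes_KE(\chi\kappa))=\omega_T\otimes_K\cL_\chi .
\]
This is the cup product of $\log\cyc$ with the dual exponential of the specialization of $z$ \cite[II, Theorem~1.4.1]{Kat}. The goal of this section is the following.

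\begin{theorem}\label{thm:local}
Let $(K_j,\kappa_j,T_j)$ be finitely many triples as above. Let $u_j\in H^1(K_j,\Lambda(\eta\kappa_j))$ satisfy $[u_j]_\chi\ne0$ for all $\chi$. Let $z$ belong to the tensor product over $\Lambda$ of the modules $H^1(K_j,T_j\otimes\Lambda(\kappa_j))$. Then
\[
\chi\longmapsto[z]_\chi\Big/\bigotimes_j[u_j]_\chi\ \in\ \bigotimes_j(\omega_{T_j}\otimes_{K_j}C)
\]
is admissible at every flag.
\end{theorem}

Fix a flag. We may assume that all the $K_j$ equal one large field $K$, that $G_K$ acts trivially on each $T_j/p$, and that the abelian varieties are semistable. Dividing a Tate module by its toric part changes neither $\omega_T$ nor $[z]_\chi$. After doing so, $V$ is crystalline and $V\otimes C$ is a sum of copies of $C$ and $C(1)$.

Put $a_0=1+p^b$ and choose $g_0\in G_K$ with $\cyc(g_0)=a_0$. For a point $x\in\Omega_N$, let $J_x$ be the polydisc about $x$ that \eqref{eq:hensel} identifies with $\{|X_i-X_i(x)|\le|X_i(x)|^{p^b}\text{ for all }i\}$. Here and below, $N$ is increased whenever necessary. By \eqref{eq:hensel}, the map $1+X_i\mapsto(1+X_i)^{a_0}$ lifts to an automorphism $\sigma$ of $\Omega_N$ which preserves every $J_x$. By uniqueness of the lift and \eqref{eq:large},
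\begin{equation}\label{eq:galois}
\sigma(\chi)=g_0(\chi)\quad\text{in }\Omega_N,\text{ for }\chi\text{ in a cell.}
\end{equation}

We first study one triple at a time. Write $\kappa=\prod\gamma_i^{\rho_i}$. We may assume that $K$ was chosen so that $\xi_j^{\rho_j}=1$ for $j>k$. We distinguish two cases, according to whether some $\rho_i$ with $i\le k$ is ramified.

\subsection{The ramified case}
Let $i\le k$ be the least index for which $\rho_i$ is ramified. Put $\rho=\rho_i$, $X=X_i$ and $Y=Y_i$. Let $J$ be an affinoid subdomain or a point of $\Omega_N$, defined over a finite extension of $K$. We set
\[
\cB_J^+=\cB^+\hot_{\Zp[[X]]}\cO^+(J),\qquad\cB_J=\cB^+_J[1/p].
\]
For large $N$, the elements $p,X_{i+1},\dots,X_k$ are divisible in $\cO^+(J)$ by any prescribed power of $X$. So Proposition~\ref{prop:period} applies to $T\otimes\cO^+(J)(\kappa)$.

On a cell, $H^0$ and $H^2$ of $V\otimes E(\chi\kappa)$ vanish, since $\chi\kappa$ has large order on inertia. Hence $R\Gamma(K,T\otimes\Lambda(\kappa))\otimes^L\cK_K$ is homotopy equivalent to a vector space $\HH(T)$ in degree one. The maps and homotopies involved are bounded on some $\Omega_N$. So a basis of $\HH(T)$ gives a basis of every $H^1(K,V\otimes\cO(J)(\kappa))$, and the cohomology in other degrees vanishes. At each point, the lattice spanned by this basis differs from the integral cohomology by a bounded power of $p$.

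A point of $\Omega_N$ has \emph{level} $n$ if $p^{-n}\le\ord X<p^{1-n}$. It is \emph{near} if $|1+X-\zeta|\le|X|^{p^b}$ for some $\zeta\in\mu_{p^\infty}$, which then has order $p^n$. Otherwise it is \emph{far}. The points of a cell are near, of level $n_i$. Let $\bB=\bigcap_n\varphi^n(B^+_{\mathrm{cris}})$.

\begin{lemma}\label{lem:t}\leavevmode
\begin{itemize}
\item[(a)] The map $\Ainf\to\cB_J$ extends continuously to $\bB$. For fixed $\beta\in\bB$, the element $\varphi^n(\beta)$ is bounded at the points of level $n$, uniformly in $n$.
\item[(b)] At the far points of level $n$, the element $\varphi^n(t)=p^nt$ has an inverse, which is bounded uniformly in $n$.
\item[(c)] Let $x$ be near, of level $n$, and let $J$ be $x$ or $J_x$. Then $t$ is not a zero divisor in $\cB_J$, and $\theta\varphi^{-n}$ induces an isomorphism $\cB_J/t\cong C\hot_{\Qp}\cO(J)$.
\end{itemize}
\end{lemma}
\begin{proof}
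If $\ord X\ge p^{-n}$ on $J$, then $[p^\flat]^{p^{n+1}}\in(p,X^{p^n})\cB_J^+=p\cB_J^+$. So $\varphi^{n+1}$ extends to a map $A_{\max}=\Ainf\langle[p^\flat]/p\rangle\to\cB_J^+$. Since $\varphi$ is bijective on $\bB\subset A_{\max}[1/p]$, this proves (a).

In the factor indexed by $a$, we have $[\epsilon]^a\equiv1+X\bmod X^{p^b}$. Let $\Phi_j$ be the $p^j$-th cyclotomic polynomial. If $|1+X-\zeta|>|X|^{p^b}$ for all its roots $\zeta$, then $\Phi_j([\epsilon]^a)/\Phi_j(1+X)$ is a unit of $\cB_J^+$. These units tend to $1$. At a far point, the product formula for the logarithm thus shows that $t$ is a unit of $\cB^+_J$ times $\log(1+X)$. Part (b) follows, because
\[
\ord(p^n\log(1+X))=\ord((1+X)^{p^n}-1)\le p^{n+b}\ord X\le p^{b+1}.
\]

In (c), the same argument gives $t\cB_J=\xi\cB_J$, where $\xi=\Phi_n([\epsilon])$ generates $\ker(\theta\varphi^{-n})$. Now $\cB_J$ is the quotient of $\mathcal R=(\cB^+\hot_{\Zp}\cO^+(J))[1/p]$ by $f=X\otimes1-1\otimes X$. The element $\xi$ is regular in $\mathcal R$, and $f$ is regular in $\mathcal R/\xi=\prod_a(C\hot\cO(J))\langle y\rangle$. Hence $\xi$ is regular in $\cB_J$. The factors of $\mathcal R/(\xi,f)$ are the rings of functions on the parts of $J\times_{\Qp}C$ where $|1+X-\zeta_n^a|\le|X|^{p^b}$. These parts form a partition.
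\end{proof}

The next lemma interpolates the choice of an embedding of $K$ into the coefficient field.

\begin{lemma}\label{lem:idem}
There are $G_K$-invariant idempotents $\be\in Y^{-s}\cB_J^+$, compatible as $J$ varies, such that at every point of a cell the image of $\be$ in $C\otimes_{\Qp}E$ cuts out the factor $C\otimes_KE$.
\end{lemma}
\begin{proof}
Inside the factor $a=1$ of $\cB_J^+$, take the summand on which each $c\in W(\FF)\subset\Ainf$ equals $\varphi^{-\bar n_i}(c)\in\cO^+(J)$. There $Q_i([\bar y])\equiv[\epsilon]-1\equiv Q_i(Y)\bmod X^{p^b}$, and $Q_i'(Y)$ is a unit times $Y^s$. Put
\[
\be_0=\frac1{Q_i'(Y)}\cdot\frac{Q_i(Y)-Q_i([\bar y])}{Y-[\bar y]},
\]
where the second quotient is a power series in $Y$ and $[\bar y]$. Then
\begin{equation}\label{eq:e0}
(Y-[\bar y])\be_0\in X^{p^b}Y^{-s}\cB_J^+,\qquad\be_0-1\in(Y-[\bar y])Y^{-s}\cB_J^+ .
\end{equation}
So $\be_0^2-\be_0\in Y^{s+1}\cB_J^+$, and $\be=\frac12+(\be_0-\frac12)(1+4\be_0^2-4\be_0)^{-1/2}$ is an idempotent congruent to $\be_0$ modulo $Y\cB_J^+$. It is the only one, and so it is invariant by \eqref{eq:large}. We extend it by zero to the other summands.

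At a point of a cell, the image of $\be$ lies in $K\otimes_{\Qp}E$. For $g\in G_{\Qp}$, evaluate it by $c\otimes x\mapsto g(c)x$. If $g=1$, the value is $1$ by \eqref{eq:e0}. Conversely, suppose that the value is $1$. Then $g$ fixes $\zeta_b$ and $\FF$, and \eqref{eq:e0} gives $|Y(\chi)-gy_{n_i}|<|Y(\chi)|^s$. Hence $|g\bar y-\bar y|<|\bar y|^s$. After multiplying $g$ by an element of $G_K$, we may assume that it fixes $\epsilon$. Then $\bar Q(g\bar y)=\bar Q(\bar y)$, so $g\bar y=\bar y$ by Hensel's lemma. Thus $g$ fixes $K$.
\end{proof}

By Proposition~\ref{prop:period}, $\be$ acts on the modules $H^1(K,V\otimes\cO(J)(\kappa))$ by a bounded analytic matrix. It therefore acts on $\HH(T)$, and $[z]_\chi=[\be z]_\chi$. The map $H^1(K,E(\chi\kappa))\to H^1(K,C\otimes_{\Qp}E(\chi\kappa))$ is bijective when $\chi\kappa\ne1$, as it is dual to the exponential map on local units. By Lemma~\ref{lem:idem}, $\be\HH(\Zp)$ is thus a line. Let $\ell$ be a generator. Then $[\ell]_\chi\ne0$ on a cell, and we put
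\[
\phi_\chi(z)=[z]_\chi/[\ell]_\chi\in\omega_T\otimes_KE
\]
for $z$ in $\HH(T)$ or in its fibre at $\chi$. By construction,
\begin{equation}\label{eq:trivial}
\big(\chi\mapsto\phi_\chi(z)\big)\in\cK_K\qquad\text{for }z\in\HH(\Zp).
\end{equation}

\begin{proposition}\label{prop:approx}
For $z\in H^1(K,T\otimes\Lambda(\kappa))$, the germ $\chi\mapsto\phi_\chi(z)$ satisfies \textup{(A1)}.
\end{proposition}
\begin{proof}
Let $\alpha:T\to\cO_C$ be a suitably scaled coordinate of the projection $V\to\omega_T\otimes_KC$. Given $m$, choose a large field $K'\supset K$ such that $G_{K'}$ acts trivially on $T/p^m$ and the values of $\alpha$ on a basis of $T$ are congruent modulo $p^m$ to elements $c_l\in K'$. By local duality, $f=\kappa(g)-\cyc(g)$ kills $H^2(K',\Lambda(\kappa))$ for every $g\in G_{K'}$. Take $g$ in the inertia group with $\rho(g)\ne0$, so that $\ord f(\chi)\le1$ on a cell. The coordinates of $fz$ modulo $p^m$ then lift to cocycles $z_l$ of $G_{K'}$ with values in $\Lambda(\kappa)$. At $\chi$, we obtain
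\[
\alpha(fz)=\sum_lc_lz_l+p^mw,
\]
where $w$ is a cocycle with values in $\cO_C\otimes_{\Zp}\cO_E(\chi\kappa)$. By \eqref{eq:trivial} for $K'$, the germs $[z_l]_\chi/[\ell]_\chi$ lie in $\cK$. It remains to bound $[w]_\chi/[\ell]_\chi$ on a cell by a constant that is independent of $m$ and $K'$.

The character $\chi\kappa$ factors through a ramified $\Zp$-extension of $K'$. Its completion is perfectoid, so the class of $pw$ is inflated from its Galois group. A cocycle of $\Zp$ is given by an arbitrary value at a generator, and $\theta\varphi^{-n_i}$ is surjective for a perfectoid field. Hence the class of $pw$ lifts to $\Ainf\otimes\cO_E(\chi\kappa)$, and so to $\cB^+_J(\kappa)$ for the point $J=\chi$ and the field $K'$.

Multiply the lift by the idempotent attached to $K'$ and apply Proposition~\ref{prop:period}. We find $c'$, independent of $\chi$, and $z'\in H^1(K',\cO_E(\chi\kappa))$ whose image in $H^1(K',C\otimes_{\Qp}E(\chi\kappa))$ is $X^{c'}p[w]_\chi$ on the factor $C\otimes_{K'}E$ and zero on the other factors. The group $\Gal(K'/K)$ permutes the factors freely. Therefore the corestriction of $z'$ to $K$ has image $X^{c'}p[w]_\chi$ in $\cL_\chi$. This corestriction is an integral class over $K$, so its image under $\phi_\chi$ is bounded independently of $K'$. Finally, $|X|^{c'}\ge|p|$ on a small enough cell.
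\end{proof}

The following operator will give the lower bound (A2).

\begin{proposition}\label{prop:sigma}
There is a $\sigma^*$-semilinear operator $\sigma$ on $\be\HH(T)$ with the following properties for $\chi$ in a cell.
\begin{itemize}
\item[(a)] $\phi_\chi(\sigma z)=g_0(\phi_\chi(z))$.
\item[(b)] The fibre at $\chi$ is a direct sum $\HH_\chi^0\oplus\ker\phi_\chi$. The map $\phi_\chi:\HH^0_\chi\to\omega_T\otimes_KE$ is an isomorphism, and its inverse is bounded independently of $\chi$.
\item[(c)] If $\sigma^j$ fixes $\chi$, it acts by $1$ on $\HH_\chi^0$ and by $a_0^j$ on $\ker\phi_\chi$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\DD=\DD_{\mathrm{cris}}(V)$ and $h=\dim V$. The comparison isomorphism restricts to
\[
t\,\DD\otimes\bB\subset V\otimes\bB\subset\DD\otimes\bB
\]
(apply \cite[\S3.2]{Ber02} to $V(-1)$ and to the dual of $V$). Let $\Pi$ be the matrix of the second inclusion. Then $\theta(\Pi)$ is the projection of $V\otimes C$ onto $\omega_T\otimes C=\mathrm{Fil}^0\DD_K\otimes C$, and $\varphi^n(\Pi)\Pi^{-1}$ has entries in $W(\FF)[1/p]$.

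The matrix $\varphi^n(\Pi)$ defines an equivariant map $V\otimes\be\cB_J(\kappa)\to\be\cB_J(\kappa)^h$. We express the induced map on $H^1$ in terms of $\ell$ and a basis of $\be\HH(T)$, using Proposition~\ref{prop:period}. This gives a matrix $M_n$ of analytic functions on $\Omega_N$, defined over $K$. The $M_n$ differ by constant invertible matrices on the left, and $M_{n_i}(\chi)=\phi_\chi$ on a cell. By Lemma~\ref{lem:t}(a),(b) and Proposition~\ref{prop:period}, $M_n$ is bounded at the points of level $n$ and has a bounded inverse at the far ones, uniformly in $n$. Define
\[
\sigma z=M_n^{-1}\sigma^*(M_nz).
\]
This is independent of $n$, and (a) follows from \eqref{eq:galois}. The matrix $M_n^{-1}\sigma^*(M_n)$ is meromorphic, and it is regular and bounded at the far points. We must show the same at the near points.

Let $x$ be near, of level $n$, and let $J=J_x$. By Lemma~\ref{lem:t}(c), $\be\cB_J/t$ is the sum of the rings $C_\tau=C\hot_{K,\tau}\cO(J)$, where $\tau$ runs through some subset of $\Gal(K/\Qp)$. The cokernel of $\varphi^n(\Pi)$ is killed by $t$, so we have an exact sequence
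\[
0\to V\otimes\be\cB_J\to(\be\cB_J)^h\to\bigoplus_\tau(\DD_K/\omega_T)\otimes_KC_\tau\to0 .
\]
As $H^2(K,t\cB_J(\kappa))=H^2(K,\cO(J)(1)(\kappa))=0$, the class $\ell$ generates $H^1(K,C_\tau(\kappa))$. Let $w_\tau\in\cO(J)$ be the Sen weight of $\kappa$ at $\tau$. After a finite base change, Sen's theory \cite{Sen} computes this cohomology group as the cokernel of $w_\tau$ on an invertible module. Its annihilator is therefore $(w_\tau)$. So the image of $M_n$ on $J$ consists of the vectors whose image in $(\DD_K/\omega_T)\otimes_{K,\tau}\cO(J)/w_\tau$ vanishes for each $\tau$. Since $\sigma^*\kappa=\kappa^{a_0}$, we have $\sigma^*w_\tau=a_0w_\tau$. The image is thus stable under $\sigma^*$, and $M_n^{-1}\sigma^*(M_n)$ is regular on $J$.

Consider the disc through $x$ on which only $Y$ varies and $|X-X(x)|\le|X(x)|^{p^b-1}$. Its points outside $J_x$ are far, since $p^b-1>p^{b-1}$. The maximum principle on this disc bounds $M_n^{-1}\sigma^*(M_n)$ at $x$. Hence $\sigma$ preserves $\be\HH(T)$.

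Now let $x=\chi$ lie in a cell. By Lemma~\ref{lem:idem}, only $\tau=1$ occurs. In a basis of $\DD_K$ that begins with a basis of $\omega_T$, we have $M_n=\diag(1,w_1)M'$ in block form, with $M'$ invertible on $J$. Moreover $w_1(\chi)=0$. Let $\HH_\chi^0$ be spanned by the first block of columns of $M'(\chi)^{-1}$. The matrix of $\sigma^j$ is $M'^{-1}\diag(1,a_0^j)\,\sigma^{j*}(M')$, which gives (c). The first block of columns of $M'^{-1}$ is also that of $M_n^{-1}$. It is therefore regular on the disc above, and bounded by the maximum principle. This proves (b).
\end{proof}

\subsection{The unramified case}\label{S:unr}
Suppose now that $\rho_1,\dots,\rho_k$ are unramified. Then $\kappa$ is unramified as a character with values in $\cO_K[[X_1,\dots,X_k]]$. By Hilbert's Theorem 90, $W(\overline\FF_p)[[X_1,\dots,X_k]](\kappa)$ contains an invariant unit $\upsilon$. We use $\upsilon(\chi)\log\cyc$ in place of $[\ell]_\chi$ as a basis of $\cL_\chi$.

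Let $z$ be a cocycle with values in $T\otimes\Lambda(\kappa)$, and let $\alpha$ be as in the proof of Proposition~\ref{prop:approx}. Then $\alpha(z)/\upsilon$ is a power series whose coefficients are cocycles with values in $\cO_C$. Their classes in $H^1(K,C)=K\log\cyc$ are bounded. So the coordinates of $\chi\mapsto\phi_\chi(z)$ lie in $\cK_K$. In this case we replace $\be\HH(T)$ by $\omega_T\otimes_K\cK_K$, the class $\be z$ by this germ, $\phi_\chi$ by evaluation and $\sigma$ by $\sigma^*$. Propositions~\ref{prop:approx} and \ref{prop:sigma} then hold trivially.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\HH$ be the tensor product of the spaces $\be\HH(T_j)$, with the product operator $\sigma$ and the product map $\phi_\chi$. It suffices to show that $\chi\mapsto\phi_\chi(z)$ is admissible, since we may apply this to each $u_j$ and divide. Condition (A1) follows from Proposition~\ref{prop:approx}.

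For (A2), view $z$ in $\HH$, and let $z,\sigma z,\dots,\sigma^{m-1}z$ be a basis of the $\cK_K$-span of all the $\sigma^jz$. By Lemma~\ref{lem:field}, these vectors span a $\sigma$-stable subbundle $\mathcal N$ over some $\Omega_N$. By the same lemma, the coordinates of a vector in any fibre of $\mathcal N$ are bounded by a constant times its norm. Proposition~\ref{prop:sigma}(a) gives $\|\phi_\chi(\sigma^jz)\|=\|\phi_\chi(z)\|$. So there is $c_1$ such that, on a cell,
\begin{equation}\label{eq:gap}
\|\phi_\chi(z')\|\le c_1\|z'\|\,\|\phi_\chi(z)\|\qquad\text{for all }z'\in\mathcal N_\chi .
\end{equation}
By \eqref{eq:galois}, some $\sigma^j$ with $j>0$ fixes $\chi$. It acts semisimply on the fibre, and its fixed space is the tensor product of the spaces $\HH^0_\chi$. Let $z'$ be the projection of $z(\chi)$ to this fixed space. Then $z'\in\mathcal N_\chi$ and $\phi_\chi(z')=\phi_\chi(z)$. Also $\|z'\|\le c_2\|\phi_\chi(z)\|$ by Proposition~\ref{prop:sigma}(b). Now \eqref{eq:gap} reads $\|\phi_\chi(z)\|\le c_1c_2\|\phi_\chi(z)\|^2$, which is (A2).
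\end{proof}

\section{Proofs of the main results}\label{S:proofs}
From now on, $T$ is the Tate module of the dual abelian variety $A^t$ and $\kappa:G_F\to\Gamma$ is the projection. Put $g=\dim A$ and $D=[F:\QQ]$. Let $\Sigma$ be a finite set of primes containing the bad primes and those above $p$. For a layer $L$, we write $G=\Gal(L/F)$ and $L_p=L\otimes\Qp$. Let $\cO_{L,p}$ be the maximal order of $L_p$ and $\fd_L$ its different over $\Qp$.

A function of $L$ is called \emph{regular} if it is $O([L:F])$ and its values on the $F_n$ are of Iwasawa type. By Proposition~\ref{prop:sum}, the sum of a constructible function over the characters of $G$ is regular.

We call $f\in\Lambda$ \emph{harmless} if it vanishes at no $\chi\in\hG$. In that case $\ord f(\chi)$ is constructible by Lemma~\ref{lem:field}. By Baire's theorem, an ideal that lies in no $\ker\chi$ contains a harmless element. Consequently, if the specializations of a perfect complex at all $\chi$ have cohomology in a given range of degrees, then after inverting a harmless element it is represented by projective modules in that range. The letter $f$ will denote a harmless element, which we replace by a multiple when necessary.

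\subsection{Local terms}
\begin{lemma}\label{lem:torsion}
Let $W$ be a cofinitely generated $\Zp$-module with an action of $G_{F_v}$, where $v$ is a finite prime. Suppose that its invariants over every finite extension are finite. Then $\sum_{w\mid v}e(H^0(L_w,W))$ is regular. The same holds for $e(H^0(L,W))$ if $G_F$ acts on $W$ with this property.
\end{lemma}
\begin{proof}
Let $M$ be the dual of the invariants at the top of the tower. For $\gamma$ in the Galois group of the tower and $n\gg0$, the operator $\gamma^{p^{n+1}}-1$ on $M$ is a unit times $p(\gamma^{p^n}-1)$. So the coinvariants at level $n$ are $M/p^{n-n_0}M'$ for a fixed $M'$ of finite index, and their length is eventually affine in $n$. The number of primes of $F_n$ above $v$ is eventually a constant times $p^{(d-d_v)n}$, where $d_v$ is the rank of the decomposition group. Both required properties follow.
\end{proof}

Let $\mathcal A$ be the N\'eron model of $A$ over $F$, let $\fL=\mathrm{Lie}(\mathcal A)\otimes\Zp$, and put
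\[
\iota(L)=[\fL\otimes_{\cO_{F,p}}\cO_{L,p}:\log A(L_p)].
\]

\begin{lemma}\label{lem:iota}
We have $\iota(L)=O([L:F])$, and $\iota(F_n)$ is of Iwasawa type up to $O(p^{(d-1)n})$. Under the hypothesis of Theorem~\ref{thm:B}, $\iota$ is regular.
\end{lemma}
\begin{proof}
The contribution of $w\mid p$ is $e(A(L_w)[p^\infty])-\ord\vol A(L_w)$, for the Haar measure defined by $\fL$. The first term is covered by Lemma~\ref{lem:torsion}. Let $v$ be the prime below $w$.

Suppose first that $v$ is unramified in $F_\infty$ or that $A$ is semistable at $v$. Then $\mathcal A^0$ commutes with base change, and the volume is $c_w|\mathcal A^0(k_w)|\,|k_w|^{-g}$. Here $c_w$ is the Tamagawa number and $k_w$ is the residue field. The last two factors give regular functions, by Lemma~\ref{lem:torsion} for the abelian part of $\mathcal A^0$. In the unramified case, $c_w$ is eventually constant. In the semistable case, the component group $\Phi$ is the cokernel of $e(L_w/F_v)$ times a fixed injection $M\to M'$ of Galois lattices \cite[\S11]{SGA}. Over $F_{n,w}$ with $n\gg0$, the Galois group acts through a fixed finite group $\Delta$. The exact sequence
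\begin{equation}\label{eq:component}
0\to M^\Delta\to M'^\Delta\to\Phi^\Delta\to H^1(\Delta,M)\to H^1(\Delta,M')
\end{equation}
shows that $\ord c_w$ is eventually affine in $n$. This proves the last assertion.

In general, let $K'/F_v$ be a finite Galois extension over which $A$ is semistable. Modulo the points that are trivial modulo $p$, the group $A(L_wK')$ has $p$-length $O([L_w:F_v])$ by the above. On intersecting with $A(L_w)$, we obtain the first assertion.

It remains to treat $K_n=F_{n,w}$ when $v$ ramifies. We need its contribution up to $O(p^{(d_v-1)n})$. Put $K_n'=K_nK'$ and $\Delta=\Gal(K'_n/K_n)$, which is independent of $n\gg0$. The different $\fd$ of $K_n'/K_n$ has valuation $O(p^{-n})$ \cite[\S3.2]{Tat}, and so has a uniformizer of $K_n$. Hence some integer $\alpha\in K'_n$ has trace $c$ with $\ord c=O(p^{-n})$. Let $\cF$ be the formal group of $A$ over $K_n'$, with Lie algebra $\fL'$, and let $\fm$ be the maximal ideal.

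Identify $\cF(\fm)$ and $\fm\fL'$ by a choice of coordinates. If $x$ is fixed by $\Delta$ in one of these groups and $\ord x>2\ord c$, then the trace of $\alpha x/c$ in the other group has the same leading term as $x$. So the valuations of the volumes of $\cF(\fm)^\Delta$ and $\fL'^\Delta$ differ by $O(p^{(d_v-1)n})$. Since the span of $\fL'^\Delta$ contains $\fd\fL'$, the latter valuation is a fixed rational multiple of $[K_n:F_v]$ up to the same error.

Finally, $B_n=A(K_n')/\cF(\fm)$ has bounded $p$-rank and $p$-length $O(n)$, and $A(K_n)/\cF(\fm)^\Delta$ lies between $|\Delta|B_n^\Delta$ and $B_n^\Delta$. If $d_v\ge2$, this is absorbed by the error. If $d_v=1$, then $B_n$ is the group of rational components up to a group of bounded order. By \eqref{eq:component}, the $p$-length of $B_n^\Delta$ is then affine in $n$ up to $O(1)$.
\end{proof}

Each embedding $\tau:F\to C$ gives, by restriction to the closure of $\tau(F)$, classes $[z]_{\chi,\tau}$ as in \S\ref{S:local}. By Shapiro's lemma, these are the components of the dual exponential of $z$ over $L_p$.

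\begin{lemma}\label{lem:u}
There is $u\in H^1(F_p,\Lambda(\eta\kappa))$ with $[u]_{\chi,\tau}\ne0$ for all $\chi$ and $\tau$, such that its dual exponential $u_L\in L_p$ has the following properties. It lies in $p^{-1}\fd_L^{-1}$, it generates $L_p$ over $F_p[G]$, and $[\fd_L^{-1}:\cO_{F,p}[G]u_L]$ is regular.
\end{lemma}
\begin{proof}
Let $\cG/\Zp$ be the formal group of height one with Tate module $\Zp(\eta^{-1})(1)$. By local duality and \cite[\S3.10]{BK}, $\exp^*$ identifies $H^1(L_p,\Zp(\eta))$ modulo torsion with the trace dual $\cG_L^*$ of $\log\cG(L_p)$. As $\log\cG(L_p)\supset p\cO_{L,p}$, this dual lies in $p^{-1}\fd_L^{-1}$. As $\cG(L_w)$ has volume $|k_w|^{-1}$, the index $[\cG_L^*:\fd_L^{-1}]$ is regular by Lemma~\ref{lem:torsion}.

After inverting $f$, the complex $R\Gamma(F_p,\Lambda(\eta\kappa))$ is a projective module of rank $D$ in degree one. By Baire's theorem, we can choose $u$ with all $[u]_{\chi,\tau}\ne0$, and classes $u_1,\dots,u_D$ that specialize to a basis at every $\chi$. The first condition says that $u_L$ is a generator. Let $U_L$ be the $\Zp[G]$-span of the dual exponentials of the $u_j$. The cone of $\Lambda^D[-1]\to R\Gamma(F_p,\Lambda(\eta\kappa))$ is acyclic at every $\chi$, so its determinant is a quotient of harmless elements. Taking Euler characteristics over $L$ and using Lemma~\ref{lem:torsion}, we see that $[\cG_L^*:U_L]$ is regular. Finally, $[\cO_{F,p}[G]u_L:U_L]$ is the sum over $\chi$ of a constant plus
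\[
\ord\det\big([u_j]_{\chi,\tau}/[u]_{\chi,\tau}\big)_{j,\tau}.
\]
This function is constructible by Theorem~\ref{thm:local} and Lemma~\ref{lem:adm}.
\end{proof}

\subsection{Selmer groups}
Let $\omega$ be the $\cO_{F,p}$-dual of $\fL$. The image $\cE_L$ of $\exp^*:H^1(L_p,T)\to\omega\otimes L_p$ is the dual lattice of $\log A(L_p)$ \cite[\S3.11]{BK}. Put $\cU_L=\omega\otimes\cO_{F,p}[G]u_L$. A $\Zp$-basis of $\omega$ identifies $\cU_L$ with $\Zp[G]^{gD}$. Both $\cE_L$ and $\cU_L$ lie in $p^{-1}\omega\otimes\fd_L^{-1}$, and
\begin{equation}\label{eq:index}
[\cE_L:\omega\otimes\fd_L^{-1}]=\iota(L).
\end{equation}

By the global Euler characteristic formula, $R\Gamma(G_\Sigma(F),T\otimes\Lambda(\kappa))[1/f]$ is represented by free modules $P^1\to P^2$ of ranks $m$ and $m-gD$. We choose bases that induce a $\Lambda$-basis of its determinant. The local complexes at $\Sigma\setminus\{v\mid p\}$ become acyclic over $\Lambda[1/f]$, and those at $p$ become projective modules in degree one. So localization is given by a map from $P^1$ to $H^1(F_p,T\otimes\Lambda(\kappa))[1/f]$. Composing it with $\exp^*$, we obtain maps
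\[
\Psi_L:\Qp[G]^m=P^1\otimes\Qp[G]\longrightarrow(P^2\otimes\Qp[G])\oplus(\omega\otimes L_p)=\Qp[G]^m,
\]
which are compatible as $L$ varies. Let $\Psi_\chi$ be the component at $\chi$ and put $r(\chi)=\dim\ker\Psi_\chi$.

\begin{proposition}\label{prop:constr}
The function $r$ is cellwise constant, and $\nu(\chi)=\ord\big(\bigwedge^{m-r(\chi)}\Psi_\chi\big)$ is constructible.
\end{proposition}
\begin{proof}
After a constant change of basis, $\Psi_\chi$ consists of rows with entries in $\Lambda[1/f]$ and one block of rows for each $\tau$. The columns of that block have the form $[z]_{\chi,\tau}/[u]_{\chi,\tau}$. Group the minors of size $j$ according to the columns, the rows of the first kind, and the number of rows in each block that they use. Each group is an antisymmetric tensor of the kind treated in Theorem~\ref{thm:local}, divided by a power of $f$. Hence $\bigwedge^j\Psi_\chi$ is admissible at every flag, for every $j$. We conclude by Lemma~\ref{lem:adm}.
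\end{proof}

Consider the Selmer complex of $T$ over $L$, formed with the Kummer conditions at $\Sigma$. By Poitou--Tate duality, its cohomology groups in degrees $1,2,3$ are the compact Selmer group of $A^t$, $\Sel_{p^\infty}(A/L)^\vee$ and $A(L)[p^\infty]^\vee$. After inverting $p$, it is represented by $\Psi_L$. The first two groups modulo torsion are therefore lattices
\[
\cS_L\subset\ker\Psi_L,\qquad\cX_L\subset\coker\Psi_L,
\]
and $r_n=\sum_{\chi\in\hG_n}r(\chi)$.

The standard lattice $\Zp[\chi]^m$ induces lattices in $\ker\Psi_\chi$ and $\coker\Psi_\chi$. For every $\chi$ we fix an isomorphism between these two lattices, compatibly with Galois conjugation. This identifies $\coker\Psi_L$ with $W_L=\ker\Psi_L$. We define the regulator
\[
\reg(L)=[\cX_L:\cS_L].
\]
It does not depend on the chosen isomorphisms.

\begin{proposition}\label{prop:formula}
The function $e(\sha_p(A/L))+\reg(L)-\iota(L)$ is regular.
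\end{proposition}
\begin{proof}
The Selmer complex maps to $R\Gamma(G_\Sigma(L),T)$. The cone has cohomology $\cE_L$ in degree one and $\bigoplus_{w\mid\Sigma}A(L_w)[p^\infty]^\vee$ in degree two. The determinant of $R\Gamma(G_\Sigma(L),T)$ over $\Zp$ is that of the standard lattices in $P^i\otimes\Qp[G]$, by our choice of bases. The torsion subgroup of $\Sel_{p^\infty}(A/L)^\vee$ is dual to $\sha_p(A/L)$. The sum of the valuations of the non-zero elementary divisors of $\Psi_\chi$ is $\nu(\chi)$. Comparing determinants, we obtain
\begin{align*}
e(\sha_p(A/L))+\reg(L)={}&\sum_\chi\nu(\chi)+[\cE_L:\cU_L]\\
&+e(A(L)[p^\infty])+e(A^t(L)[p^\infty])-\sum_{w\mid\Sigma}e(A(L_w)[p^\infty]),
\end{align*}
where $\chi$ runs through the characters of $G$. Now apply Proposition~\ref{prop:constr}, Lemmas~\ref{lem:torsion} and~\ref{lem:u}, and \eqref{eq:index}.
\end{proof}

\subsection{Growth of the regulator}
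\begin{lemma}\label{lem:regbound}
We have $\reg(L)=O([L:F])$.
\end{lemma}
\begin{proof}
The upper bound follows from Proposition~\ref{prop:formula} and Lemma~\ref{lem:iota}. For the lower bound, let $B$ be a constant $m\times m$ matrix. It induces maps $\ker\Psi_\chi\to\coker\Psi_\chi$. The determinant of each, taken in the given lattices, is a polynomial in $B$ with non-zero reduction. So there is a $B$ over $W(\overline\FF_p)$ for which these determinants are units for all characters of $G$. After extending scalars, $\reg(L)=[\cX_L:B\cS_L]$.

We may assume that $f\cS_L\subset\Zp[G]^m$ for all $L$, since the chain map to $P^\bullet$ has a power of $f$ as denominator. Likewise, we may assume that $f$ times each basis vector of $P^2$ comes from the compactly supported $H^2$ of $T\otimes\Lambda(\kappa)$, and hence maps into $\cX_L$. The lattice $\cE_L$ also maps into $\cX_L$. By \eqref{eq:index} and Lemma~\ref{lem:iota}, $[\cE_L+\cU_L:\cE_L]=O([L:F])$. Therefore $f^2B\cS_L$ lies in a lattice that contains $\cX_L$ with index $O([L:F])$. As $\ord f(\chi)$ is bounded, the lower bound follows.
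\end{proof}

By Lemma~\ref{lem:compact}, we can cover $\hG$ by finitely many cells on which $r$ is constant. Let $k_0$ be the largest length of a flag among those cells on which $r\ne0$, with $k_0=0$ if there is none. A cell of a flag of length $k$ has $\asymp p^{kn}$ elements in $\hG_n$ for large $n$. So $r_n\asymp p^{k_0n}$, unless $r$ is identically zero.

\begin{proposition}\label{prop:reg}
We have $\reg(F_n)=(d-k_0)nr_n+O(r_n)$ for $n\gg0$. If $k_0=0$, the error term is eventually constant.
\end{proposition}
\begin{proof}
Let $L\subset L'$ be layers. We regard $W_L$ as a direct summand of $W_{L'}$, with projector $\mathrm{pr}$. This projector is corestriction on $\cS_{L'}$ and the dual of restriction on $\cX_{L'}$. We may assume that $f$ kills $A^t(F_\infty)[p^\infty]$ and the dual of $A(F_\infty)[p^\infty]$. Inflation and restriction then give
\begin{equation}\label{eq:control}
f\cX_L\subset\mathrm{pr}\,\cX_{L'}\subset\cX_L,\qquad f(\cS_{L'}\cap W_L)\subset[L':L]\,\cS_L\subset\cS_{L'}\cap W_L.
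\end{equation}
If $k_0=0$, the space $W_{F_n}$ stabilizes. By \eqref{eq:control}, the lattices $\cX_{F_n}$ and $p^{-dn}\cS_{F_n}$ then form bounded monotone sequences. They stabilize too, which proves the proposition in this case.

Suppose that $k_0\ge1$. For a Galois-stable set $\Xi$ of characters of $G$ with idempotent $e_\Xi$, put
\[
r(\Xi)=\sum_{\chi\in\Xi}r(\chi),\qquad\reg_L(\Xi)=[e_\Xi\cX_L:\cS_L\cap e_\Xi W_L].
\]
Characters with $r(\chi)=0$ may be added to or removed from $\Xi$ freely. By \eqref{eq:control},
\begin{equation}\label{eq:R1}
\reg_{L'}(\Xi)=\reg_L(\Xi)+r(\Xi)\ord[L':L]+O(r(\Xi)).
\end{equation}
Suppose that $\Xi=\bigsqcup_j\Xi_j$, and that $f_j\in\Zp[G]$ vanishes on $\Xi\setminus\Xi_j$ and nowhere on $\Xi_j$. Then $e_\Xi\cX_L$ lies between $\bigoplus f_je_{\Xi_j}\cX_L$ and $\bigoplus e_{\Xi_j}\cX_L$, and there are similar inclusions for $\cS_L$. Hence
\begin{equation}\label{eq:R2}
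\Big|\reg_L(\Xi)-\sum_j\reg_L(\Xi_j)\Big|\le2\sum_j\sum_{\chi\in\Xi_j}r(\chi)\ord f_j(\chi).
\end{equation}
One may always take $f_j=|G|e_{\Xi_j}$. We claim that
\begin{equation}\label{eq:R3}
\reg_L(\Xi)=O(n\,r(\Xi))\qquad\text{for }L\subset F_n,\ n\ge1.
\end{equation}
By \eqref{eq:R2} and \eqref{eq:R1}, we may assume that $\Xi$ is the set of faithful characters of a cyclic layer $L\ne F$ and that $r(\Xi)>0$. Then $[L:F]\le2r(\Xi)$, and the other characters of $G$ are those of the subfield of index $p$. The claim follows from \eqref{eq:R1}, \eqref{eq:R2} and Lemma~\ref{lem:regbound} for these two fields.

Every $\chi$ with $r(\chi)>0$ is trivial on one of finitely many closed subgroups $H_j\subset\Gamma$ of rank at least $d-k_0$. Replacing commensurable subgroups by their intersection, we may assume that no two are commensurable. Let $H_1,\dots,H_q$ be those of rank $d-k_0$. For $j\le q$, put $f_j=\prod_{l\ne j}(h_{jl}-1)$, where $h_{jl}\in H_l$ has no non-trivial power in $H_j$. By Lemmas~\ref{lem:compact} and~\ref{lem:field}, $\ord f_j(\chi)$ is bounded wherever it is finite.

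Among the $\chi\in\hG_n$ with $r(\chi)>0$, let $\Xi_j$ consist of those with $f_j(\chi)\ne0$, and let $\Xi_0$ consist of those in no $\Xi_j$. These sets are disjoint, the characters in $\Xi_j$ are trivial on $H_j$, and $r(\Xi_0)=O(p^{(k_0-1)n})$. By \eqref{eq:R2} and \eqref{eq:R3},
\[
\reg(F_n)=\sum_{j=1}^q\reg_{F_n}(\Xi_j)+O(p^{k_0n}).
\]
Let $L_j$ be the fixed field of $H_j$ in $F_n$, so that $[L_j:F]\asymp p^{k_0n}$. The same argument over $L_j$, together with Lemma~\ref{lem:regbound}, gives
\[
\reg_{L_j}(\Xi_j)=\reg(L_j)+O(p^{k_0n})=O(p^{k_0n}).
\]
By \eqref{eq:R1}, $\reg_{F_n}(\Xi_j)=(d-k_0)n\,r(\Xi_j)+O(p^{k_0n})$. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Theorem~\ref{thm:A}(a) follows from Proposition~\ref{prop:formula} and Lemmas~\ref{lem:iota} and~\ref{lem:regbound}.

By Propositions~\ref{prop:constr} and~\ref{prop:sum}, $r_n$ is eventually a polynomial in $p^n$ of degree at most $k_0$ with periodic coefficients. So $(d-k_0)nr_n$ is of Iwasawa type. Propositions~\ref{prop:formula} and~\ref{prop:reg} now show that $e_n-\iota(F_n)$ is of Iwasawa type up to $O(r_n)$. Theorem~\ref{thm:B} follows from the last assertion of Lemma~\ref{lem:iota}. If $r_n=o(p^{dn})$, then $k_0\le d-1$ and $r_n=O(p^{(d-1)n})$. Theorem~\ref{thm:A}(b) then follows from the general estimate in the same lemma.
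\end{proof}

\end{document}
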